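# Matrix Bernstein inequalities at the free edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the amount by which the largest eigenvalue of a sum of independent random matrices exceeds the spectral edge predicted by free probability. The known general bounds on this excess contain a positive power of the matrix variance. We remove that power. For Gaussian and Rademacher series the resulting error has optimal order. For bounded summands it is a polylogarithmic multiple of a covariance parameter plus the size of one summand.

## 1. Introduction

Let $d\ge2$ and
$$Y=A+X,\qquad X=\sum\nolimits_k X_k,$$
where $A$ is a fixed Hermitian $d\times d$ matrix and the $X_k$ are finitely many independent, centered, Hermitian random matrices. Choose Hermitian $A_i$ such that $X$ has the same covariance as $\sum_i g_iA_i$, with $g_i$ independent standard Gaussians. Put
$$S(B)=\mathbb E\,XBX=\sum_iA_iBA_i,\qquad \sigma^2=\|S(I)\|,\qquad v^2=\|\mathrm{Cov}(X)\|=\sup_{|c|=1}\Big\|\sum_i c_iA_i\Big\|_F^2 .$$
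The *free edge* is
$$\Lambda=\Lambda(A,S)=\inf_{Z>0}\lambda_{\max}\big(A+Z^{-1}+S(Z)\big).$$
By Lehner's formula [7], this is the top of the spectrum of $Y_{\rm free}=A\otimes1+\sum_iA_i\otimes s_i$, where the $s_i$ are free semicircular elements. We use only the variational definition. It gives $\lambda_{\max}(A)\le\Lambda\le\lambda_{\max}(A)+2\sigma$.

### Previous results

Suppose $\|X_k\|\le R$. Tropp's matrix Bernstein inequality [1] bounds $\lambda_{\max}(Y)$ by $\lambda_{\max}(A)+C(\sigma\sqrt{\log d}+R\log d)$. Later work obtains the sharp leading term, with the following errors.

* For Gaussian $X$, Bandeira, Boedihardjo and van Handel [2] (see also [3]) bound the excess over $\Lambda$ by $C(\sigma v)^{1/2}(\log d)^{3/4}$.
* For bounded summands, Brailovskaya and van Handel [4] pay an additional $C(\sigma^{2/3}R^{1/3}(\log d)^{2/3}+R\log d)$.
* Tropp [5] lowers the cost of passing from a Gaussian matrix to a bounded sum to at most $C(\sqrt{(R\phi+v^2)\log d}+R\log d)$. Here $\phi=\mathbb E\lambda_{\max}(\sum g_iA_i)\gtrsim\sigma$.
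* Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [6, Theorem 4.6] prove for Gaussian $Y$ that $(\mathbb E\,d^{-1}\operatorname{tr}Y^{2p})^{1/2p}\le\|Y_{\rm free}\|+2v'\sqrt p$, where $v'$ is a variant of $v$. Passing to the norm costs a factor $d^{1/2p}$. Optimizing over $p$ leaves an error of order
$$\|Y_{\rm free}\|^{1/3}(v'^2\log d)^{1/3}+v'\sqrt{\log d}.$$

Since $\|Y_{\rm free}\|\ge\sigma$, each of these errors contains a positive power of $\sigma$. For a Wigner matrix with unit-variance entries, the respective powers of $d$ are $d^{1/4}$, $d^{1/3}$, $d^{1/4}$ and $d^{1/6}$. Sharper bounds are known in special cases, such as centered independent entries with $2\sigma$ in place of $\Lambda$ [13].

### New results

Let $\mathcal K(Z)$ be the block matrix whose $(i,j)$ block is $A_jZA_i$, and set
$$\kappa^2=\sup_{0\le Z\le I}\|\mathcal K(Z)\|.$$
Lemma 4 shows that $\kappa\le\min(v,\sigma)$, so one may read $v$ for $\kappa$ in the error terms. No novelty is claimed for this parameter. What is new is that **no power of $\sigma$ or $\|Y_{\rm free}\|$ appears in the errors**, for any mean and any covariance.

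**Theorem 1 (Gaussian and Rademacher series).** Let $X=\sum_i\zeta_iA_i$, where the $\zeta_i$ are independent standard Gaussians or independent uniform signs. For all $\theta>0$,
$$\mathbb E\operatorname{tr}e^{\theta Y}\le d\exp\big(\theta(\Lambda+2\kappa)+2\theta^2\kappa^2\big).$$
Consequently, for $t\ge0$,
$$\mathbb P\{\lambda_{\max}(Y)\ge\Lambda+2\kappa+t\}\le d\,e^{-t^2/8\kappa^2},\qquad \mathbb E\lambda_{\max}(Y)\le\Lambda+2\kappa+\kappa\sqrt{8\log d}.$$

The order $\kappa\sqrt{\log d}$ is optimal, even when $A=0$ and $\sigma/\kappa$ is arbitrarily large (Section 7).

**Theorem 2 (summands bounded in trace norm).** If $\operatorname{tr}|X_k|\le R$ for all $k$, then for $s>0$,
$$\mathbb P\{\lambda_{\max}(Y)\ge\Lambda+8\kappa\sqrt s+34Rs\}\le d\,e^{-s}.$$

**Theorem 3 (summands bounded in operator norm).** Suppose $\|X_k\|\le R$ for all $k$. Put $\ell=\log\big(e+\frac{\sigma}{\kappa+R}\big)$, which is at most $\log(e+\sqrt d)$. There is a universal constant $C$ such that for $s>0$,
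$$\mathbb P\{\lambda_{\max}(Y)\ge\Lambda+C(\kappa s^{3/4}+\ell Rs^{3/2})\}\le d\,e^{-s}.$$

We exclude the trivial case $X=0$, so that $\kappa>0$. Bounds for $\lambda_{\min}$ and for rectangular matrices follow by negation and dilation, as in [1].

Theorem 2 covers independent entries, graph Laplacians and sums of rank-one matrices. Here are two examples.

* If $X$ is symmetric with independent entries bounded by $1$ on and above the diagonal, the excess over $\Lambda$ is $O(\log d)$. This holds for every variance profile and every $A$.
* For the sample covariance of $n$ uniform sign vectors, with $\varrho=d/n$, we get $\lambda_{\max}\le1+2\sqrt\varrho+O(\sqrt{\log d/n}+\varrho\log d)$. The comparison theorem of [5], applied to the same sum, has error $O(\varrho^{3/4}\sqrt{\log d}+\varrho\log d)$.

I do not claim that the logarithmic powers in Theorem 3 are optimal. Its improvement over the earlier errors occurs once $\sigma/(v+R)$ exceeds a fixed power of $\log d$. All three theorems are upper bounds on the edge. They do not address the lower bounds or interior gaps studied in [2–4].

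### Sources of ideas and quoted tools

Kathuria [8] uses a regularized Lehner formula as a potential along a random walk, for matrix discrepancy. Our potential follows that idea with a different regularization. Stahl's theorem was brought into matrix concentration by Tropp [5, 14], and [14] also uses Poissonization. Section 6 uses a real, truncated version of the random characteristics of [12].

We quote three results.

**Fact A (Golden–Thompson).** For Hermitian $M,B$, we have $\operatorname{tr}e^{M+B}\le\operatorname{tr}(e^Me^B)$.

**Fact B (Heinävaara [10]; for $f=\exp$, Stahl [9]).** Let $j$ be even and let $f:\mathbb R\to\mathbb R$ be smooth with $f^{(j)}\ge0$. For Hermitian $H,B$, the function $t\mapsto\operatorname{tr}f(H+tB)$ has nonnegative $j$th derivative.

**Fact C (matrix Freedman inequality [11]).** Let $J_k$ be adapted Hermitian matrices with $\|J_k\|\le b$ and $\sum_k\mathbb E_{k-1}J_k^2\le wI$. With probability at least $1-de^{-s}$, for all $k$,
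$$\sum_{j\le k}(J_j-\mathbb E_{j-1}J_j)\le(\sqrt{2ws}+2bs)I.$$

## 2. Matrix inequalities

**Lemma 4.**

(a) $\kappa\le\min(\sigma,v)$.

(b) For $B\ge0$, $S(B)\le\kappa^2(\operatorname{tr}B)I$. In particular, $\sigma^2\le d\kappa^2$.

(c) For any matrix $B$ and any $Z\ge0$,
$$\mathbb E\,S(BXZ)S(BXZ)^*\le\kappa^4\|Z\|^2S(BB^*).$$

*Proof.* (a) Let $0\le Z\le I$. For unit block vectors $x=(x_i)$ and $y=(y_j)$, put
$$q=x^*\mathcal K(Z)y=\sum_{i,j}x_i^*A_jZA_iy_j.$$
Cauchy–Schwarz gives $|q|^2\le\sum_{i,j}|A_jx_i|^2\sum_{i,j}|A_iy_j|^2\le\sigma^4$. In a basis where $Z=\operatorname{diag}(z_l)$,
$$q=\sum_{a,b,l}z_l\Big(\sum_jy_{j,b}A_j\Big)_{al}\Big(\sum_i\bar x_{i,a}A_i\Big)_{lb}.$$
Cauchy–Schwarz in $(a,b,l)$ and the definition of $v$ give $|q|\le v^2$.

(b) For unit vectors $u,w$, put $c_i=w^*A_iu$. Testing $\mathcal K(uu^*)$ on the block vector $(\bar c_iw)_i$ gives $|c|^4\le\kappa^2|c|^2$. Thus $w^*S(uu^*)w=|c|^2\le\kappa^2$. Now diagonalize $B$.

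(c) Let $V$ be the block row $(A_iB)_i$. The $j$th block of $V\mathcal K(Z)$ is $S(BA_jZ)$. Hence the left side equals $V\mathcal K(Z)\mathcal K(Z)^*V^*$, while $VV^*=S(BB^*)$. ∎

For a map $T(B)=\sum_lK_l^*BK_l$ we have the Schwarz inequality
$$T(U^*V)^*\,T(U^*V)\le\|T(U^*U)\|\,T(V^*V).\tag{1}$$
Indeed, $T(U^*V)=\mathbf U^*\mathbf V$ for the block columns $\mathbf U=(UK_l)_l$ and $\mathbf V=(VK_l)_l$.

Next let $Z>0$, and let $x$ be Hermitian with $\|x\|\le r$ and $r\|Z\|\le\frac12$. Write
$$Z_x=(Z^{-1}-x)^{-1},\qquad G_x=xZ_xx\ge0.$$
Then
$$Z_x-Z=Z_xxZ=Z(x+G_x)Z,\qquad Z_x^2\le4Z^2,\qquad \pm(Z_x-Z)\le2rZ^2.\tag{2}$$
The first statement is the resolvent identity. The second follows from $Z_x=(I-Zx)^{-1}Z$. The third follows from $(Z^{-1}+rI)^{-1}\le Z_x\le(Z^{-1}-rI)^{-1}$.

Multiplying $Y$ by $\theta>0$ multiplies $\Lambda,\kappa,\sigma,R$ by $\theta$. We may therefore prove the exponential moment bounds at $\theta=1$.

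## 3. The potential, and the proof of Theorem 1

For $\tau,\eta>0$ and Hermitian $H$, define
$$\Phi_{\tau,\eta}(H)=\min_{Z>0}\operatorname{tr}\exp\big(H+Z^{-1}+\tau S(Z)+\eta^2Z\big).$$
Think of $H$ as the part of the sum already revealed and $\tau S$ as the covariance still to come. The minimum is attained, because the objective diverges when $\|Z\|$ or $\|Z^{-1}\|$ does. Moreover,
$$\operatorname{tr}e^H\le\Phi_{\tau,\eta}(H),\qquad \Phi_{1,\eta}(A)\le d\,e^{\Lambda+2\eta}.\tag{3}$$
For the second bound, replace a candidate $Z$ in the definition of $\Lambda$ by $(Z^{-1}+\eta I)^{-1}$. This matrix is at most $Z$ and at most $\eta^{-1}I$.

**Lemma 5.** Let $Z$ be a minimizer, and let $M$ be the corresponding exponent. Put
$$\rho=e^M/\operatorname{tr}e^M,\qquad T(B)=\tau S(ZBZ)+\eta^2ZBZ.$$
Then:

(a) $\operatorname{tr}\rho T(B)=\operatorname{tr}\rho B$ for all Hermitian $B$.

(b) $\|Z\|\le1/\eta$ and $\operatorname{tr}\rho S(Z^2)\le1/\tau$.

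(c) $\mathbb E\operatorname{tr}\rho\,T(X)^2\le\big(\sqrt\tau\,\kappa^2/\eta+\eta/\sqrt\tau\big)^2$.

*Proof.* Differentiating the objective in the direction $ZBZ$ gives (a). Since $S$ is self-adjoint for the trace inner product, (a) is equivalent to
$$\rho=\tau ZS(\rho)Z+\eta^2Z\rho Z.$$
Taking traces gives $\tau\operatorname{tr}\rho S(Z^2)\le1$. The identity also gives $\eta^2Z\rho Z\le\rho$. Evaluate this on an eigenvector of $Z$ and use $\rho>0$ to obtain $\|Z\|\le1/\eta$.

By Lemma 4(c) and part (b),
$$\tau^2\,\mathbb E\operatorname{tr}\rho\,S(ZXZ)^2\le\tau^2\kappa^4\eta^{-2}\operatorname{tr}\rho S(Z^2)\le\tau\kappa^4/\eta^2.$$
Also,
$$\eta^4\,\mathbb E\operatorname{tr}\rho(ZXZ)^2=\eta^4\operatorname{tr}\big(Z\rho Z\,S(Z^2)\big)\le\eta^2\operatorname{tr}\rho S(Z^2)\le\eta^2/\tau.$$
Minkowski's inequality gives (c). ∎

*Proof of Theorem 1.* Write $\Phi_\tau=\Phi_{\tau,\kappa\sqrt\tau}$ and $S_1(B)=S(B)+\kappa^2B$. Let $\xi=\sum_i\varepsilon_iA_i$ with independent signs $\varepsilon_i$. This matrix is bounded and has the covariance of $X$.

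Fix $\tau_0\in(0,1)$. Take $\tau\in[\tau_0,1]$, a Hermitian $H$, and $Z,M,\rho,T$ as in Lemma 5. For small $\alpha>0$, use
$$Z'=(Z^{-1}-\sqrt\alpha\,\xi)^{-1}$$
as a candidate for $\Phi_{\tau-\alpha}(H+\sqrt\alpha\,\xi)$. The change in $Z^{-1}$ cancels the change in $H$. The new exponent is therefore $M+\Delta$, where
$$\Delta=\tau S_1(Z'-Z)-\alpha S_1(Z')=\sqrt\alpha\,T(\xi)+\alpha\big(T(\xi Z\xi)-S_1(Z)\big)+O(\alpha^{3/2}).$$
The error is uniform in $H$ and $\tau$, since $\|Z\|\le1/(\kappa\sqrt{\tau_0})$.

We have $\mathbb ET(\xi)=0$. Lemma 5 gives
$$\mathbb E\operatorname{tr}\rho T(\xi Z\xi)=\operatorname{tr}\rho S(Z)\le\operatorname{tr}\rho S_1(Z),\qquad \mathbb E\operatorname{tr}\rho T(\xi)^2\le4\kappa^2.$$
By Fact A,
$$\mathbb E\,\Phi_{\tau-\alpha}(H+\sqrt\alpha\,\xi)\le\Phi_\tau(H)\,\mathbb E\operatorname{tr}\rho e^\Delta\le\Phi_\tau(H)\big(1+2\kappa^2\alpha+O(\alpha^{3/2})\big).$$

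Iterate this with $N$ independent copies of $\xi$ and $\alpha=(1-\tau_0)/N$, and apply (3). Let $N\to\infty$ and then $\tau_0\to0$. The central limit theorem and Fatou's lemma yield
$$\mathbb E\operatorname{tr}\exp\Big(A+\sum_ig_iA_i\Big)\le d\,e^{\Lambda+2\kappa+2\kappa^2}.$$

For signs, note that $\varphi(t)=\operatorname{tr}e^{H+tA_i}$ is entire of exponential type. Its even Taylor coefficients are nonnegative by Fact B. Hence $\mathbb E\varphi(\varepsilon_i)\le\mathbb E\varphi(g_i)$, and we can replace the signs by Gaussians one at a time.

Rescaling gives the bound for every $\theta>0$. Markov's and Jensen's inequalities, optimized over $\theta$, give the two consequences. ∎

## 4. Reduction to a compound Poisson process

The preceding proof reveals the covariance at a constant rate. The next lemma lets us do the same for any bounded independent sum, without increasing the covariance. Define
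$$\nu_k=\tfrac3{16}\,\mathrm{Law}(2X_k)+\tfrac1{16}\,\mathrm{Law}(-2X_k),\qquad \nu=\sum\nolimits_k\nu_k.$$
Then $\int x^{\otimes j}d\nu_k=\mathbb EX_k^{\otimes j}$ for $j=1,2,3$. In particular, $\nu$ is centered and $\int xBx\,d\nu=S(B)$. Lemmas 4(c) and 5(c) depend only on second moments, so they hold with $\int d\nu$ in place of $\mathbb E$.

Let $(P_t)_{t\ge0}$ be the compound Poisson process with jump intensity $\nu$.

**Lemma 6.** Let $f(y)=e^{\theta y}$, or let $f(y)=(y-\lambda)_+^p$ with $\lambda\in\mathbb R$ and an integer $p\ge8$. Then
$$\mathbb E\operatorname{tr}f(Y)\le\mathbb E\operatorname{tr}f(A+P_1).$$

*Proof.* By mollification, we may assume that $f$ is smooth, with $f^{(4)},f^{(6)}\ge0$ and at most exponential growth. Write $P_1=\sum_kP^{(k)}$, where the $P^{(k)}$ are independent compound Poisson variables with intensities $\nu_k$. Replacing one summand at a time, it suffices to show
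$$\mathbb E\operatorname{tr}f(H+X_k)\le\mathbb E\operatorname{tr}f(H+P^{(k)})$$
for each fixed $H$.

Let $\mathcal R(B)$ be $\operatorname{tr}f(H+B)$ minus its cubic Taylor polynomial in $B$. The variables $X_k$ and $P^{(k)}$ have the same moments of orders one, two and three. So we need only compare their expected remainders.

With $\varphi(t)=\operatorname{tr}f(H+tB)$, Taylor's formula gives
$$\mathcal R(aB)=\frac{a^4}6\int_0^1(1-u)^3\varphi^{(4)}(au)\,du.$$
By Fact B, $\varphi^{(4)}$ is nonnegative and convex. Thus $\mathcal R\ge0$. Since $u=\frac34(2u)+\frac14(-2u)$, convexity also gives
$$\tfrac3{16}\mathcal R(2B)+\tfrac1{16}\mathcal R(-2B)\ge4\mathcal R(B).$$
The measure $\nu_k$ has mass $1/4$. Keeping only the event that there is exactly one jump,
$$\mathbb E\mathcal R(P^{(k)})\ge e^{-1/4}\int\mathcal R\,d\nu_k\ge4e^{-1/4}\,\mathbb E\mathcal R(X_k)\ge\mathbb E\mathcal R(X_k).\qquad∎$$

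For small $\alpha$, an *$\alpha$-step* is a random matrix with law $\alpha\nu+(1-\alpha|\nu|)\delta_0$, where $|\nu|$ is the total mass. The sum of $N$ independent $(t/N)$-steps converges to $P_t$ in total variation, by the Poisson approximation to the binomial distribution.

## 5. Proof of Theorem 2

The jumps satisfy $\operatorname{tr}|x|\le r:=2R$. Assume first that $r\le1/4$. In this section, set
$$\eta_\tau^2=\tau\kappa^2+4r^2,\qquad \Phi_\tau=\Phi_{\tau,\eta_\tau}.$$
Fix $H$ and $\tau\in[1/d,1]$, and take $Z,M,\rho,T$ from Lemma 5. Then $r\|Z\|\le\frac12$, so (2) applies.

Use $Z_x$ as a candidate for $\Phi_{\tau-\alpha}(H+x)$. The exponent is
$$M+\Delta_x-\alpha S_1(Z_x),\qquad \Delta_x=T(x)+T(G_x).$$

*Size of a jump.* Lemma 4(b) and Lemma 5(b) give
$$\|T(|x|)\|\le(\tau\kappa^2+\eta_\tau^2)\|Z\|^2r\le2r.$$
Also $0\le G_x\le2r\|Z\|\,|x|\le|x|$ and $\pm x\le|x|$. Hence $\|\Delta_x\|\le4r\le1$.

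*First moment.* By Lemma 5(a,b) and (2),
$$\int\operatorname{tr}\rho\Delta_x\,d\nu=\int\operatorname{tr}\rho G_x\,d\nu\le\operatorname{tr}\rho S(Z)+2r/\tau.$$

*Second moment.* Lemma 5(c) gives
$$\int\operatorname{tr}\rho T(x)^2d\nu\le4\kappa^2+4r^2/\tau.$$
Apply (1) with $U=|x|^{1/2}$ and $V=\operatorname{sgn}(x)|x|^{1/2}Z_xx$. Here $U^*V=G_x$ and $V^*V\le4r\,xZ^2x$. Therefore $T(G_x)^2\le8r^2T(xZ^2x)$, and Lemma 5(a,b) gives
$$\int\operatorname{tr}\rho T(G_x)^2d\nu\le8r^2/\tau.$$

Now use $e^y\le1+y+\frac34y^2$ on $[-1,1]$ and $\Delta_x^2\le2T(x)^2+2T(G_x)^2$. Since $2r+18r^2\le7r$,
$$\int(\operatorname{tr}\rho e^{\Delta_x}-1)\,d\nu\le\operatorname{tr}\rho S(Z)+6\kappa^2+7r/\tau.$$
For an $\alpha$-step $\xi$, Fact A therefore gives
$$\frac{\mathbb E\,\Phi_{\tau-\alpha}(H+\xi)}{\Phi_\tau(H)}\le1-\alpha\operatorname{tr}\rho S_1(Z)+\alpha\int(\operatorname{tr}\rho e^{\Delta_x}-1)\,d\nu+O(\alpha^2)\le1+\alpha\Big(6\kappa^2+\frac{7r}\tau\Big)+O(\alpha^2).$$
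The error is uniform in $H$ and $\tau$, because $\|Z\|\le1/(2r)$.

Take $\alpha=1/N$ with $d\mid N$, and iterate from $\tau=1$ down to $\tau=1/d$. The terms $\alpha/\tau$ sum to at most $\log d$. Then pass to $\operatorname{tr}e^H$ by (3). For each of the remaining $N/d$ steps, use
$$\mathbb E\operatorname{tr}e^{H+\xi}\le\operatorname{tr}(e^H\mathbb Ee^\xi)\le(1+\alpha\sigma^2)\operatorname{tr}e^H.$$
These steps cost a total factor of at most $e^{\sigma^2/d}\le e^{\kappa^2}$.

Let $N\to\infty$. Fatou's lemma, (3) with $\eta_1\le\kappa+2r$, Lemma 6 and rescaling give
$$\mathbb E\operatorname{tr}e^{\theta Y}\le d\exp\Big(\theta\big(\Lambda+2\kappa+8R+14R\log d\big)+7\theta^2\kappa^2\Big),\qquad 0<\theta\le\frac1{8R}.$$
Choose $\theta=\min\{\sqrt{s/7}/\kappa,\ 1/(8R)\}$. By Markov's inequality, outside an event of probability at most $de^{-s}$,
$$\lambda_{\max}(Y)<\Lambda+2\kappa+8R+14R\log d+2\kappa\sqrt{7s}+8Rs.$$
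The theorem is trivial unless $s\ge\log d\ge\log2$. In that range the right side is at most $\Lambda+8\kappa\sqrt s+34Rs$. ∎

## 6. Proof of Theorem 3

With only an operator norm bound on $x$, the jump $S(ZxZ)$ can be as large as $r\|S(Z^2)\|$. We first treat a short time interval that starts with $S(Z^2)$ bounded. We then reduce to that situation by a congruence.

In the next two lemmas, $\nu$ is any finite centered measure on Hermitian matrices of norm at most $r$. The map $S$, the parameter $\kappa$ and the process $P_t$ are those associated with $\nu$.

**Lemma 7.** There is a universal $c\in(0,\frac12]$ with the following property. Suppose that
$$s\ge1,\qquad \kappa^4s\le c,\qquad rs\le c,\qquad 0<Z_0\le I,\qquad S(Z_0^2)\le2I.$$
With probability at least $1-2de^{-s}$, there exists $Z>0$ such that
$$P_c+Z^{-1}+(1-c)S(Z)\le Z_0^{-1}+S(Z_0)+2\sqrt s\,I.$$

*Proof.* Let $\alpha=c/N$, and let $\xi_1,\dots,\xi_N$ be independent $\alpha$-steps. Given $Z=Z_{k-1}$, define
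$$Z'=\big(Z^{-1}-\xi_k+\alpha S(Z)\big)^{-1},\qquad Z_k=\min(Z',1),$$
where the minimum is applied to the eigenvalues. Put
$$M_k=\sum_{j\le k}\xi_j+Z_k^{-1}+Z_k+(1-k\alpha)S(Z_k),\qquad H_k=S(Z_k^2).$$
Replacing $z>0$ by $\min(z,1)$ does not increase any of $z$, $z^2$ and $z+z^{-1}$. Hence
$$M_k-M_{k-1}\le J_k:=Z'-Z+(1-k\alpha)S(Z'-Z),$$
$$H_k-H_{k-1}\le J_k':=S(Z'^2-Z^2).$$

*Claim.* There is a universal $C_1$, independent of $c$, such that for all large $N$ the following hold whenever $H_{k-1}\le4I$:
$$\begin{gathered}\|J_k\|,\ \|J_k'\|\le C_1r,\qquad \mathbb E_{k-1}J_k,\ \mathbb E_{k-1}J_k'\le C_1\alpha I,\\ \mathbb E_{k-1}J_k^2\le C_1\alpha I,\qquad \mathbb E_{k-1}J_k'^2\le C_1\alpha(\kappa^4+r^2)I.\end{gathered}\tag{4}$$

To prove the claim, write $T(B)=S(ZBZ)$. Since $T(I)\le4I$, positivity and (1) give, for Hermitian $B$,
$$\|T(B)\|\le4\|B\|,\qquad T(B)^2\le4T(B^2).\tag{5}$$
Put $G=xZ_xx$, $G'=xZ_x^2x$ and $F=\int x(Z_x-Z)x\,d\nu$. From (2), $Z\le I$ and $S(Z^2)\le4I$,
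$$\|G\|\le2r^2,\qquad \|G'\|\le4r^2,\qquad G^2\le r^2G',\qquad \int G'd\nu\le16I,\qquad \|F\|\le8r.\tag{6}$$
Also $(Z_x-Z)^2=ZG'Z$.

When $\xi_k=x$, we have $Z'=Z_x-\alpha Z_xS(Z)Z_x+O(\alpha^2)$. Here and below, the $O(\cdot)$ terms may depend on $\nu$ but are uniform over $0<Z\le I$. Thus $J_k=j(x)+O(\alpha)$ and $J_k'=j'(x)+O(\alpha)$, where
$$j(x)=Z(x+G)Z+(1-k\alpha)T(x+G),$$
$$j'(x)=T(Zx+xZ)+T(ZG+GZ+G').$$
With (5) and (6), this proves the norm bounds in (4).

Since $\xi_k\ne0$ with probability $O(\alpha)$,
$$\mathbb E_{k-1}J_k=\alpha\big(ZFZ+(1-k\alpha)T(F)\big)+O(\alpha^2),$$
$$\mathbb E_{k-1}J_k'=\alpha\,T\Big(ZF+FZ+\int G'd\nu\Big)+O(\alpha^2).$$
These give the bounds on the means.

The conditional second moments are $\alpha\int j^2d\nu+O(\alpha^2)$ and $\alpha\int j'^2d\nu+O(\alpha^2)$. It suffices to bound the integrated square of each term of $j$ and $j'$. We use $(B+B^*)^2\le2(BB^*+B^*B)$.

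* By (6), $\int(Z(x+G)Z)^2d\nu=Z\big(\int G'd\nu\big)Z\le16I$.
* By (6), the integrals of $G^2$, $G'^2$ and $(ZG+GZ)^2$ are each at most $64r^2I$. By (5), the integrated squares of $T(G)$ and $T(ZG+GZ+G')$ are then at most a universal multiple of $r^2I$.
* By Lemma 4(c), $\int T(x)^2d\nu\le4\kappa^4I$.
* We have $T(Zx+xZ)=S(Z^2xZ)+S(ZxZ^2)$, and the two terms are adjoint to each other. By Lemma 4(c), the integrated square is at most $2\kappa^4(S(Z^4)+S(Z^2))\le16\kappa^4I$.

This proves the claim.

Stop the process at the first $k$ with $H_k\not\le4I$, and set all later $J$ and $J'$ to zero. Apply Fact C to both sequences. With probability at least $1-2de^{-s}$, up to and including the stopping time,
$$H_k\le\big(2+3C_1c+2c\sqrt{C_1}\big)I,\qquad M_k\le M_0+\big(3C_1c+\sqrt{2C_1cs}\big)I.$$
For a small universal $c$, the first bound is at most $3I$, so the process never stops. The second bound then gives $M_N\le M_0+\sqrt s\,I$.

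Since $Z_0\le I$ and $Z_N>0$, the choice $Z=Z_N$ proves the assertion with $\sum_k\xi_k$ in place of $P_c$. Convergence in total variation finishes the proof. ∎

**Lemma 8.** For every Hermitian $A$ and every $s\ge1$, with probability at least $1-2de^{-s}$,
$$\Lambda\big(A+P_c,(1-c)S\big)\le\Lambda(A,S)+C(\kappa s^{3/4}+rs^{3/2}).$$

*Proof.* Put $\delta=\kappa(s/c)^{1/4}+rs/c$ and $\epsilon=2\sqrt s\,\delta$. Choose $W>0$ with
$$A+W+S(W^{-1})\le(\Lambda(A,S)+\epsilon)I.$$
On positive semidefinite matrices, the map
$$Q\mapsto\epsilon I+\tfrac12S\big(W^{-1}-(W+Q)^{-1}\big)$$
is continuous, order preserving and bounded. Its iterates starting from $0$ increase to a fixed point $Q\ge\epsilon I$. With $Z_*=(W+Q)^{-1}$, the fixed point equation reads
$$S(Z_*)=S(W^{-1})-2Q+2\epsilon I.\tag{7}$$
The resolvent identity gives $W^{-1}-Z_*=Z_*(Q+QW^{-1}Q)Z_*\ge Z_*QZ_*$. Therefore
$$S(Z_*QZ_*)\le2Q.\tag{8}$$

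Let $D=Q/(2\sqrt s)\ge\delta I$, and push $\nu$ forward by $x\mapsto D^{-1/2}xD^{-1/2}$. The new jumps have norm at most $r/\delta$. By the definition of $\kappa$, the new parameter is at most $\kappa/\delta$. The new covariance map is
$$\widetilde S(B)=D^{-1/2}S(D^{-1/2}BD^{-1/2})D^{-1/2}.$$
The matrix $Z_0=D^{1/2}Z_*D^{1/2}$ is at most $I$, because $Z_*^{-1}\ge D$. By (8), $\widetilde S(Z_0^2)\le2I$. So Lemma 7 applies.

Undo the congruence. With the stated probability, there is $Z>0$ such that
$$P_c+Z^{-1}+(1-c)S(Z)\le Z_*^{-1}+S(Z_*)+Q=W+S(W^{-1})+2\epsilon I,$$
where the equality is (7). Hence $\Lambda(A+P_c,(1-c)S)\le\Lambda(A,S)+3\epsilon$. ∎

*Proof of Theorem 3.* Take $\nu$ from Section 4, so that $r=2R$. Put $\tau_j=(1-c)^j$ and $m=\lceil2\ell/c\rceil$.

For $j=0,\dots,m-1$, condition on $P_{1-\tau_j}$ and apply Lemma 8 with mean $A+P_{1-\tau_j}$ and intensity $\tau_j\nu$. This handles the increment of $P$ over $[1-\tau_j,1-\tau_{j+1}]$. The parameter of $\tau_j\nu$ is $\sqrt{\tau_j}\,\kappa$, and these values have a geometric sum. Outside an event of probability at most $2mde^{-s}$,
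$$\lambda_{\max}(A+P_{1-\tau_m})\le\Lambda(A+P_{1-\tau_m},\tau_mS)\le\Lambda+C(\kappa s^{3/4}+mRs^{3/2}).$$

The remaining increment has matrix variance $\tau_m\sigma^2\le e^{-2\ell}\sigma^2\le(\kappa+R)^2$. Apply Fact C to its approximating steps. Its largest eigenvalue is at most $(\kappa+R)\sqrt{2s}+4Rs$, except with probability $de^{-s}$.

Write $u(s)=\kappa s^{3/4}+\ell Rs^{3/2}$ and $V=(\lambda_{\max}(A+P_1)-\Lambda)_+$. We have shown that
$$\mathbb P\{V>Cu(s)\}\le(2m+1)de^{-s}\qquad(s\ge1).$$
Let $p\ge\max\{8,\log((2m+1)d)\}$ be an integer, and let $\mathsf e$ be a standard exponential variable. Then $V$ is stochastically dominated by $Cu(p+\mathsf e)\le Cu(p)(1+\mathsf e/p)^{3/2}$. It follows that $\mathbb EV^p\le(C'u(p))^p$. Lemma 6 now gives
$$\mathbb E(\lambda_{\max}(Y)-\Lambda)_+^p\le\mathbb E\operatorname{tr}(A+P_1-\Lambda I)_+^p\le d\,(C'u(p))^p.$$
By Markov's inequality, $\mathbb P\{\lambda_{\max}(Y)\ge\Lambda+eC'u(p)\}\le de^{-p}$.

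We may assume $s\ge\log d$. Lemma 4(b) gives $\ell\le\log(e+\sqrt d)$, so $m=O(\log d)$. Hence $p=\lceil C''s\rceil$ is admissible for a universal $C''\ge1$, and the theorem follows. ∎

## 7. Optimality of Theorem 1

Fix $n\ge2$ and $m\ge n+1$. Let $Y$ be the direct sum of $m$ independent copies of the $(n+1)\times(n+1)$ matrix
$$\sum_{j=1}^ng_j(E_{0j}+E_{j0}).$$
Then $d=m(n+1)\le m^2$, $\sigma=\sqrt n$ and $v=\sqrt2$. Lemma 4 gives $1\le\kappa\le\sqrt2$. Choosing $Z=\operatorname{diag}(1,n^{-1/2},\dots,n^{-1/2})$ in each block shows that $\Lambda\le\sqrt n+1$.

The largest eigenvalue of $Y$ is the maximum of $m$ independent $\chi_n$ variables. Their density $q(y)\propto y^{n-1}e^{-y^2/2}$ has its mode at $y_0=\sqrt{n-1}$. Since $\operatorname{Var}\chi_n\le1$, Chebyshev's inequality gives $q(y_0)\ge3/16$. For $y\ge y_0$ we have $(\log q)''\ge-2$, so $q(y_0+t)\ge\frac3{16}e^{-t^2}$ for $t\ge0$. Thus
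$$\mathbb P\{\chi_n\ge y_0+\sqrt{\log m}-1\}\ge\frac3{16m}.$$
Consequently, with probability at least $1-e^{-3/16}>1/6$,
$$\lambda_{\max}(Y)\ge\Lambda+\sqrt{\tfrac12\log d}-3.$$
The maximum is a $1$-Lipschitz function of the Gaussians, so its variance is at most $1$. The same lower bound therefore holds for $\mathbb E\lambda_{\max}(Y)$ with $6$ in place of $3$. Since $n$ is arbitrary, an error of order $\kappa\sqrt{\log d}$ is necessary however large $\sigma/\kappa$ is.
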